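\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage,colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}

\title[The volume growth threshold for Milnor's conjecture]{Milnor's Conjecture and Almost Quadratic Volume Growth for Open Manifolds with Nonnegative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sormani proved that an open manifold with nonnegative Ricci curvature and linear volume growth has a finitely generated fundamental group. Without a growth condition this statement, known as Milnor's conjecture, is false by the work of Bru\`e--Naber--Semola and Wu--Yan.

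We determine the exact volume growth at which the conjecture breaks down. For every $n\ge4$ and every function $\varphi(r)\to\infty$, we construct an open $n$-manifold with positive Ricci curvature and infinitely generated fundamental group such that the manifold and its universal cover both have volume growth $o(r^2\varphi(r))$. In particular, the conjecture fails for parabolic manifolds.

A short complementary argument shows that the factor $\varphi$ cannot be removed: volume growth $O(r^2)$ forces finite generation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Milnor \cite{Mil68} conjectured that an open (complete and noncompact) manifold $M$ with nonnegative Ricci curvature has a finitely generated fundamental group. The volume growth of such a manifold is at least linear \cite{Yau76} and at most Euclidean, and the conjecture holds at both extremes. The Euclidean case is due to Li \cite{Li86} and Anderson \cite{An90}, and the linear case to Sormani.

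\begin{thm}[\cite{Sor00}]\label{Linear}
If an open manifold $M$ has $\Ric\ge0$ and $\vol(B_r(p))=O(r)$, then $\pi_1(M)$ is finitely generated.
\end{thm}

This theorem is the first step in a structure theory for slow volume growth. Under the same hypotheses, Navarro--Pan--Zhu \cite{NPZ24} proved that $\pi_1(M)$ is virtually $\Z^k$, and Huang--Huang \cite{HH25} proved that the universal cover splits off $\R^k$. Virtual abelianness was extended in \cite{NPZ26} to subquadratic relative volume growth, under a diameter hypothesis that guarantees finite generation.

In general, Milnor's conjecture is false. Bru\`e--Naber--Semola \cite{BNS25,BNS23} found counterexamples in dimensions $n\ge6$, and Wu--Yan \cite{WY26} found them in dimensions $n=4,5$. Wu and Yan also showed that their examples can be arranged to satisfy
\[
\liminf_{r\to\infty}\frac{\log\vol(B_r(p))}{\log r}=1,\qquad
\limsup_{r\to\infty}\frac{\log\vol(B_r(p))}{\log r}=n-1\ge3.
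\]
One is led to ask how much volume growth an infinitely generated fundamental group requires. Our main result says that anything more than quadratic is enough.

\begin{mainthm}\label{Example}
Let $n\ge4$, and let $\varphi$ be a positive function with $\varphi(r)\to\infty$ as $r\to\infty$. There is an open $n$-manifold $(M,p)$ with $\Ric>0$ and $\pi_1(M)\cong\Z[\frac12]/\Z$ such that
\begin{equation}\label{Growth}
\lim_{r\to\infty}\frac{\vol(B_r(p))}{r^2\varphi(r)}=0,\qquad
\liminf_{r\to\infty}\frac{\vol(B_r(p))}{r\varphi(r)}=0.
\end{equation}
The universal cover $(\tilde M,\tilde p)$ also satisfies \eqref{Growth}.
\end{mainthm}

The Pr\"ufer group $\Z[\frac12]/\Z$ is not finitely generated. The range of dimensions is optimal, since the conjecture holds for $n\le3$ (see \cite{Liu13}). To show that the growth rate is optimal too, we include a short proof of the following complement.

\begin{mainthm}\label{Quadratic}
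If an open manifold $M$ has $\Ric\ge0$ and $\vol(B_r(p))=O(r^2)$, then $\pi_1(M)$ is finitely generated.
\end{mainthm}

The two theorems give an exact threshold.

\begin{cor}\label{Threshold}
Let $n\ge4$, and let $\varphi$ be positive and nondecreasing. Milnor's conjecture holds for the class of open $n$-manifolds with $\Ric\ge0$ and $\vol(B_r(p))=O(r^2\varphi(r))$ if and only if $\varphi$ is bounded.
\end{cor}

A complete manifold with $\int^\infty r\,dr/\vol(B_r(p))=\infty$ is parabolic (see \cite{Gri99}). Taking $\varphi(r)=\log(2+r)$, we see that parabolicity cannot replace the volume hypothesis in Theorem~\ref{Linear}.

\begin{cor}
For every $n\ge4$, there is an open $n$-manifold $M$ with $\Ric>0$ such that $M$ and $\tilde M$ are parabolic and $\pi_1(M)$ is not finitely generated.
\end{cor}

\begin{rem}
Our construction is specific to the prime $2$. We do not know whether $\Z[\frac13]/\Z$, or an infinitely generated torsion-free group, can occur with the growth rates of Theorem~\ref{Example}.
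\end{rem}

Theorem~\ref{Example} rests on the following quantitative statement. For a Riemannian manifold $E$ with compact boundary, put
\[
v_E(\rho):=\vol\{x\in E\mid d(x,\partial E)\le\rho\}.
\]

\begin{prop}\label{Key}
Let $m\ge2$ and $\eps\in(0,\frac14)$. There are constants $C_m$, depending only on $m$, and $C_\eps$, depending only on $m$ and $\eps$, with the following property. For every sufficiently large $R$, there is a complete simply connected $(m+1)$-manifold $Z$ with boundary, with $\Ric\ge0$ and an isometric involution $\iota$, such that:
\begin{enumerate}
\item $\partial Z$ has two components, which $\iota$ exchanges. Each has a collar isometric to $([0,1)\times S^m,\ dr^2+(1+\eps r)^2g_{S^m})$.
\item Outside a compact set, $Z$ is a half cylinder over $(S^m,k)$, and $\iota$ acts on the factor $S^m$ preserving orientation. The metric $k$ is joined to a round metric by a smooth path of $\iota$-invariant metrics with $\Ric>0$.
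\item $v_Z(\rho)\le C_m(\rho+\eps\rho^2)$ for $\rho\le R/2$, and $v_Z(\rho)\le C_\eps\rho^2$ for $\rho\ge R/2$.
\end{enumerate}
\end{prop}

We now describe the proofs and their sources. The topological scheme is that of Wu--Yan \cite{WY26}. One starts with $D^2\times S^m$, attaches the mapping torus of an involution of a ball with two holes, removes the holonomy of the new boundary, and repeats. The alternation of branching and untwisting goes back to \cite{BNS25}. Stretching a round cross-section into a long thin one is the idea of Perelman's neck \cite{Per97}, which is used in \cite{WY26}.

The new point is that $C_\eps$ in Proposition~\ref{Key} does not depend on $R$. The earlier stages of the construction force $\eps$ to be very small, and the next branching then raises the ratio $\vol(B_r)/r^2$ to a very large value. The proposition lets us postpone this increase, without making it worse, until $\varphi$ has overtaken it. To achieve this, we flatten the cone of slope $\eps$ onto a thin planar sector with fibers of bounded size. The sector has quadratic growth and can be continued as far as we like. We then open its angle to $\pi/2$ by a deformation whose estimates are invariant under rescaling the plane. Two such quadrants fit together to form a half strip.

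For Theorem~\ref{Quadratic}, we combine Sormani's uniform cut lemma with a two-variable analogue of the Calabi--Yau volume estimate.

Section 2 collects preliminary material, and Section 3 proves Proposition~\ref{Key}. Theorem~\ref{Example} is proved in Section 4 and Theorem~\ref{Quadratic} in Section 5. The appendix contains the proof of a deformation lemma.

\section{Preparations}

\subsection{Conventions}
\begin{itemize}
\item In the construction, $n=m+2$ with $m\ge2$. The unit round metric is $g_{S^m}$. A \emph{round} metric may have any radius.
\item The positive constants $c$ and $C$ may change at each occurrence. Those written $c_\eps$ and $C_\eps$ depend only on $m$ and $\eps$.
\item We fix a smooth nondecreasing function $\sigma:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.
\end{itemize}

\subsection{Cylindrical ends}
Let $k$ be a metric on $S^m$ with $\Ric>0$, let $\alpha$ be an isometry of $k$, and let $h>0$. Define
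\[
\Sigma(k,\alpha,h):=(S^m\times\R,\ k+d\xi^2)\big/\big\langle(x,\xi)\mapsto(\alpha x,\xi+h)\big\rangle .
\]
Its fundamental group is $\Z$. A \emph{collar of slope $\eps$} over $\Sigma=\Sigma(k,\alpha,h)$ is $[0,1)\times\Sigma$ with one of the two metrics
\begin{equation}\label{Collar}
dr^2+(1+\eps r)^2k+d\xi^2,\qquad dr^2+k+(1+\eps r)^2d\xi^2.
\end{equation}

A \emph{capped cylinder} over $\Sigma$ is a connected open manifold $W$ with $\Ric\ge0$, and $\Ric>0$ at some point, that is the union of a compact core and a Riemannian product $[0,\infty)\times\Sigma$. We write $W_D$ for the union of the core and $[0,D]\times\Sigma$.

\begin{lem}\label{Tilt}
Let $W$ be a capped cylinder over $\Sigma$, let $D\ge1$, and let $\mathcal U$ be a $C^\infty$-neighborhood of the metric of $W_D$. For every sufficiently small $\eps>0$ and either collar in \eqref{Collar}, there is a metric in $\mathcal U$ that has $\Ric>0$ in the interior of $W_D$ and is continued smoothly by that collar.
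\end{lem}

The proof is a conformal deformation in the spirit of Ehrlich \cite{Ehr76}, and is given in the appendix.

\subsection{Warped products over surfaces}

\begin{lem}\label{Warp}
Let $b$ be a metric on a surface, with Gauss curvature $K$. If a smooth positive function $w$ satisfies
\begin{equation}\label{WarpCond}
|\nabla w|\le1,\qquad \Hess w\le\min\{K,0\}\,w\,b,
\end{equation}
then $b+w^2g_{S^{m-1}}$ has $\Ric\ge0$.
\end{lem}

\begin{proof}
The mixed Ricci terms vanish. The Ricci tensor on the base, and its value on a unit vector tangent to the fiber, are
\[
Kb-(m-1)\frac{\Hess w}{w},\qquad -\frac{\Delta w}{w}+(m-2)\frac{1-|\nabla w|^2}{w^2}.\qedhere
\]
\end{proof}

\subsection{Halfway points of short generators}
The next statement combines the halfway lemma and the uniform cut lemma of Sormani. The points $q_j$ are the midpoints of the loops representing the short generators.

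\begin{thm}[\cite{Sor00}]\label{Cut}
For $n\ge3$ there is $S=S(n)\in(0,1)$ with the following property. Suppose that $(M^n,p)$ is open, $\Ric\ge0$, and $\pi_1(M)$ is not finitely generated. Then there are points $q_j$ with $R_j:=d(p,q_j)\to\infty$ such that
\[
d(x,q_j)\ge d(x,p)-R_j+SR_j\qquad\text{whenever }d(x,p)\ge2R_j.
\]
\end{thm}

\section{Opening a Thin Cone at an Arbitrary Scale}

This section proves Proposition~\ref{Key}. Fix a smooth function $\chi:[0,\pi]\to[0,1]$ that vanishes near $0$, is nondecreasing on $[0,\frac\pi2]$, and satisfies $\chi(\pi-s)=\chi(s)$ and $\int_0^\pi\chi=\frac\pi2$. We will choose $\Lambda\ge3$ depending only on $m$ and $\eps$. We always assume $R\ge2/\eps$.

\subsection{The neck}
On $\{r\ge1/\eps,\ 0\le s\le\pi\}$, define
\begin{gather*}
A:=1+(\eps^{-1}-2)\,\sigma\Big(\frac{\log(r/R)}{\log\Lambda}\Big)\chi(s),\\
b:=dr^2+(\eps rA)^2ds^2,\qquad y:=\eps r\sin s.
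\end{gather*}
Then
\begin{equation}\label{Abounds}
1\le A\le\eps^{-1}-1,\qquad A_s\cos s\ge0,\qquad r|A_r|+r^2|A_{rr}|\le\frac{C_\eps}{\log\Lambda}.
\end{equation}
Moreover, $A_r$ and $A_{rr}$ vanish outside
\[
G:=\{R\le r\le\Lambda R,\ s\in\operatorname{supp}\chi\}.
\]

The function $\min\{y,\,3+\sqrt{y/R}\}$ of $y\ge0$ is concave and has one corner, which lies in $(3,4)$. Smoothing the corner gives a smooth concave function $\psi$ with
\[
\psi(y)=y\ \text{ for }y\le2,\qquad \psi(y)=3+\sqrt{y/R}\ \text{ for }y\ge4.
\]
By concavity, $0<\psi'\le1$ and $y\psi'\le\psi$. Put $w:=\psi(y)$, and consider the metric
\begin{equation}\label{Neck}
b+w^2g_{S^{m-1}}\qquad\text{on }[1/\eps,\infty)\times S^m.
\end{equation}
Near $s=0$ and $s=\pi$, and also for $r\le2/\eps$, this is the cone metric $dr^2+\eps^2r^2g_{S^m}$. Hence it is smooth and has the collar required in (1).

\begin{lem}\label{NeckRic}
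There is $\Lambda=\Lambda(m,\eps)$ such that \eqref{Neck} has $\Ric\ge0$ for all sufficiently large $R$.
\end{lem}

\begin{proof}
Let $e_1=\partial_r$ and $e_2=(\eps rA)^{-1}\partial_s$, with dual coframe $e^1,e^2$. Then $e_1y=\eps\sin s$ and $e_2y=A^{-1}\cos s$, so $|\nabla w|\le|\nabla y|\le1$. Direct computation gives
\begin{gather*}
K=-\frac{A_{rr}+2A_r/r}{A},\qquad \Hess y(e_1,e_1)=0,\qquad \Hess y(e_1,e_2)=-\frac{A_r\cos s}{A^2},\\
\Hess y(e_2,e_2)=-\frac y{r^2}\Big(\frac1{\eps^2A^2}-1\Big)-\frac{A_s\cos s}{\eps rA^3}+\frac{A_r}{A}\,\frac yr .
\end{gather*}
Since $(1-\eps)^{-2}-1\ge\eps$, it follows from \eqref{Abounds} that
\begin{equation}\label{Hessy}
\Hess y\le-\frac{\eps y}{r^2}(e^2)^2+2|A_r|\,b.
\end{equation}
We also have
\begin{equation}\label{Hessw}
-\frac{\Hess w}{w}=-\frac{y^2\psi''}{\psi}\Big(\frac{dy}{y}\Big)^2-\frac{y\psi'}{\psi}\,\frac{\Hess y}{y}.
\end{equation}
Outside $G$, these formulas give $K=0$ and $\Hess w\le0$, so \eqref{WarpCond} holds there.

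On $G$, the function $\sin s$ has a positive lower bound. Thus $y\ge c_\eps r\ge c_\eps R\ge4$ when $R$ is large. With $q:=\sqrt{y/R}\ge c_\eps$, we get
\[
\frac{y\psi'}{\psi}=\frac{q}{2(3+q)}\ge c_\eps,\qquad
-\frac{y^2\psi''}{\psi}=\frac{q}{4(3+q)}\ge c_\eps .
\]
Furthermore, $dy/y=r^{-1}(e^1+Be^2)$, where $B=(\eps A)^{-1}\cot s$ satisfies $|B|\le C_\eps$. Hence $(e^1+Be^2)^2+\eps(e^2)^2\ge c_\eps b$. By \eqref{Abounds}, \eqref{Hessy} and \eqref{Hessw},
\[
-\frac{\Hess w}{w}\ge\Big(c_\eps-\frac{C_\eps}{\log\Lambda}\Big)\frac b{r^2},\qquad
|K|\le\frac{C_\eps}{r^2\log\Lambda}\qquad\text{on }G.
\]
None of these constants depends on $R$ or $\Lambda$. So \eqref{WarpCond} holds on $G$ once $\Lambda$ is large in terms of $m$ and $\eps$. Lemma~\ref{Warp} completes the proof.
\end{proof}

We fix this $\Lambda$, and call the part $r\le\Lambda R$ of \eqref{Neck} the \emph{neck}.

\subsection{Joining two necks}
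For $r\ge\Lambda R$, the function $A$ depends only on $s$. There $b=dr^2+r^2d\vartheta^2$, where $\vartheta=\eps\int_0^sA$ runs from $0$ to
\[
\eps\pi+(1-2\eps)\frac\pi2=\frac\pi2 .
\]
This part of the base is therefore a Euclidean quadrant minus a quarter disc. We use the coordinates $X=r\cos\vartheta$ and $Y=r\sin\vartheta$.

Extend $y$ to the whole quadrant as a homogeneous function $y(X,Y)$ of degree one. Near the edge $Y=0$ it equals $\eps r\sin(\vartheta/\eps)$. Away from the origin, it is thus smooth and odd in $Y$ along this edge, with $y_Y(X,0)=1$. The symmetric statement holds along $X=0$. By \eqref{Hessy}, $y$ is concave and
\begin{equation}\label{yXX}
y_{XX}\le-\frac{\eps Y^2}{r^4}\,y,\qquad y_{YY}\le-\frac{\eps X^2}{r^4}\,y.
\end{equation}
A nonnegative strictly concave function on $[0,\infty)$ has positive derivative. Hence $y_X>0$ and $y_Y>0$ in the open quadrant.

Put $L:=4\Lambda R$. Choose smooth concave functions $\beta:[0,2L]\to[0,L]$ and $\gamma:[0,\infty)\to[0,L]$ that equal the identity on $[0,L/2]$, such that
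\[
\beta(2L-X)=\beta(X),\qquad \beta''(L)<0,\qquad \gamma\text{ is constant on }[L,\infty).
\]
Let $P$ be the flat half strip $[0,2L]\times[0,\infty)$ minus the open quarter discs of radius $\Lambda R$ at its two corners. On $P$, define
\[
w(X,Y):=\psi\big(y(\beta(X),\gamma(Y))\big).
\]
The functions $y$ and $\psi$ are concave and nondecreasing in each variable, so $w$ is concave. Also $|\nabla w|\le1$. By Lemma~\ref{Warp}, the metric $dX^2+dY^2+w^2g_{S^{m-1}}$ has $\Ric\ge0$.

Along each straight edge of $P$, the function $w$ is odd in the normal coordinate and has normal derivative $1$. So the metric closes up smoothly when the fibers over these edges are collapsed. Near each circular arc it agrees with the part $r\ge\Lambda R$ of \eqref{Neck}. We attach a neck along each arc and call the result $Z$.

The manifold $Z$ is homeomorphic to $\R^{m+1}$ minus two open balls, so it is simply connected. Let $\theta\mapsto\bar\theta$ be a reflection of $S^{m-1}$. The map
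\[
\iota(X,Y,\theta):=(2L-X,\,Y,\,\bar\theta)
\]
extends to an isometric involution of $Z$ that exchanges the necks. This proves (1).

\subsection{The cross-section}
The part $Y\ge L$ of $Z$ is a half cylinder over
\[
k=dX^2+w_0(X)^2g_{S^{m-1}},\qquad w_0(X):=w(X,L).
\]
We have $w_0''\le\psi'\cdot(y_{XX}\beta'^2+y_X\beta'')$. This is negative on $(0,2L)$, because $\beta'$ vanishes only at $L$ and $\beta''(L)<0$. Near the endpoints, $\psi(y)=y$ and \eqref{yXX} applies. Therefore $w_0''\le-cw_0$ on $[0,2L]$ for some $c>0$.

For $u\in[0,1]$, put
\[
w_u:=(1-u)w_0+u\,\frac{2L}\pi\sin\frac{\pi X}{2L}.
\]
These functions satisfy an inequality of the same form. They are symmetric about $L$, and odd at the endpoints with slopes $\pm1$. Hence $dX^2+w_u^2g_{S^{m-1}}$ is a smooth path of $\iota$-invariant metrics of positive sectional curvature. Its endpoint is round, and $\iota$ acts on it as a product of two reflections. This proves (2).

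\subsection{The volume}
Let $\rho\le R/2$. The points within distance $\rho$ of $\partial Z$ lie in the necks and have $r\le\rho+1/\eps\le R$. There $A=1$ and $w\le\psi(R)=4$. Hence
\[
v_Z(\rho)\le C_m\int_{1/\eps}^{\rho+1/\eps}\eps r\,dr\le C_m(\rho+\eps\rho^2).
\]

Now let $\rho\ge R/2$. Throughout $Z$ we have $w\le\psi(2L)=3+\sqrt{8\Lambda}$. The bases of the necks have area at most $C\Lambda^2R^2$. A point over $P$ within distance $\rho$ of $\partial Z$ has $Y\le\Lambda R+\rho$. Since $\Lambda$ depends only on $m$ and $\eps$,
\[
v_Z(\rho)\le C_\eps\big(\Lambda^2R^2+2L(\Lambda R+\rho)\big)\le C_\eps\rho^2 .
\]
This proves (3) and completes the proof of Proposition~\ref{Key}.

\section{Infinite Generation and Almost Quadratic Volume Growth}

\subsection{A cycle of three extensions}
We consider three types of cross-sections $\Sigma(k,\alpha,h)$.
\begin{itemize}
\item[(I)] $k$ is round and $\alpha$ is the identity.
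\item[(II)] $\alpha$ preserves orientation, and $k$ is joined to a round metric by a smooth path of $\alpha$-invariant metrics with $\Ric>0$.
\item[(III)] $k$ is round and $\alpha$ preserves orientation.
\end{itemize}
An \emph{extension of $\Sigma$ of slope $\eps$ ending in $\Sigma'$} is a complete connected $n$-manifold $E$ with boundary and with $\Ric\ge0$ such that:
\begin{itemize}
\item near $\partial E$, it is a collar of slope $\eps$ over $\Sigma$;
\item outside a compact set, it is a half cylinder over $\Sigma'$;
\item $\pi_1(\Sigma')\to\pi_1(E)$ is an isomorphism.
\end{itemize}
Its \emph{degree} is the index of the image of $\pi_1(\Sigma)$ in $\pi_1(E)\cong\Z$.

\begin{lem}\label{Cycle}
Let $\Sigma$ have type {\rm(I)}, {\rm(II)} or {\rm(III)}, and let $\phi:(0,\infty)\to[1,\infty)$ be nondecreasing and unbounded. There is $C=C(\Sigma)$ such that, for every $\delta>0$ and all sufficiently small $\eps>0$, the manifold $\Sigma$ has an extension $E$ of slope $\eps$ with
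\begin{equation}\label{Slow}
v_E(\rho)\le C\rho+\delta\rho^2\phi(\rho)\qquad\text{for all }\rho>0.
\end{equation}
In the three cases, $E$ ends in a cross-section of type {\rm(II)}, {\rm(III)}, {\rm(I)} and has degree $2$, $1$, $1$, respectively.
\end{lem}

\begin{proof}
\textbf{From (I) to (II).} Since $\phi$ and $\delta$ are arbitrary, we may rescale and assume $k=g_{S^m}$. Take $Z$ from Proposition~\ref{Key}, and put
\[
E:=(Z\times\R)\big/\big\langle(z,\xi)\mapsto(\iota z,\xi+h/2)\big\rangle .
\]
The stabilizer of each component of $\partial Z\times\R$ is generated by the translation of length $h$. Thus $E$ is an extension of $\Sigma$ of degree $2$ ending in type (II), and $v_E=\frac h2v_Z$. Take $\eps$ so small that $hC_m\eps\le\delta$. Then take $R$ so large that $hC_\eps\le\delta\phi(R/2)$. Now \eqref{Slow} follows from Proposition~\ref{Key}(3).

\medskip
The other two extensions are slowly varying cylinders of a familiar kind; compare \cite{CN13,BNS25,WY26}. For a large $T$, choose a smooth concave function $f$ on $[0,\infty)$ such that
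\begin{gather*}
f(t)=1+t\ \text{ on }[0,1],\qquad f(t)=2\sqrt{1+t}\ \text{ on }[4,T],\\
f\text{ is constant on }[T+1,\infty).
\end{gather*}
Put $a(t):=\sigma\big(\log(t/4)/\log(T/4)\big)$, with $a(0)=0$. The derivative $a'$ is supported in $[4,T]$, and on this interval
\begin{equation}\label{fa}
-\frac{f''}{f}=\frac1{4(1+t)^2},\qquad |a'|\le\frac{C}{(1+t)\log T}.
\end{equation}
Below, $f$, $a$ and their derivatives are evaluated at $t=\eps r$, and $T$ depends only on $\Sigma$. In both cases $E$ is diffeomorphic to $[0,\infty)\times\Sigma$, and $r$ is the distance to $\partial E$. The level sets of $r$ have volume bounded independently of $\eps$. Thus $E$ has degree $1$ and $v_E(\rho)\le C\rho$, so only the curvature needs to be checked.

\medskip
\textbf{From (II) to (III).} Let $k_u$, $u\in[0,1]$, be the given path, with $k_0=k$. After multiplying by constants, we may assume that all $k_u$ have the same volume. Let $\omega_u$ be the mean zero solution of $\Delta_{k_u}\omega_u=-\frac12\operatorname{tr}_{k_u}\dot k_u$. By uniqueness, it is $\alpha$-invariant. Pulling back by the flow of $\nabla\omega_u$, we may assume that all $k_u$ have the same volume form.

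Consider $dr^2+f^2k_a$ on $[0,\infty)\times S^m$, and let $U$ be a unit vector tangent to $S^m$. Since $\dot k$ is traceless, the Riccati, Codazzi and Gauss equations give
\begin{gather*}
\Ric(\partial_r,\partial_r)=\eps^2\Big(-m\frac{f''}f-\frac14a'^2|\dot k|^2\Big),\\
|\Ric(\partial_r,U)|\le\frac{C\eps|a'|}f,\qquad \Ric(U,U)\ge\frac c{f^2}-C_T\eps^2,
\end{gather*}
where $c$ and $C$ depend only on the path. Take $T$ large, and then $\eps$ small. On $[4,T]$, the diagonal terms are at least $\eps^2/(4(1+t)^2)$ and $c/(2f^2)$. By \eqref{fa}, their product exceeds the square of the mixed term. Elsewhere the mixed term vanishes and the diagonal terms are nonnegative. Hence $\Ric\ge0$.

We let $E$ be the product of this manifold with $\R$, divided by $(r,x,\xi)\mapsto(r,\alpha x,\xi+h)$.

\medskip
\textbf{From (III) to (I).} Write $\alpha=\exp(J)$ for a Killing field $J$ of the round metric $k$. On $E=[0,\infty)\times(\R/\Z)\times S^m$, take the metric
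\[
dr^2+h^2f^2d\xi^2+\big|dx+(1-a)J\,d\xi\big|_k^2 .
\]
The map $(x,\xi)\mapsto(\exp(\xi J)x,h\xi)$ identifies its initial part with the second collar in \eqref{Collar}. For large $r$, it is a half cylinder over a cross-section of type (I).

Outside $4\le t\le T$, the metric is locally the product of $k$ and a surface of nonnegative curvature. In general, it is a Riemannian submersion with totally geodesic fibers over a surface of curvature $-\eps^2f''/f$. Let $e_1,e_2$ be the horizontal lifts of the unit coordinate fields. The vertical part of $[e_1,e_2]$ is $\Omega J$, where $\Omega=\eps a'/(hf)$. For a unit vertical vector $U$, O'Neill's formulas \cite[Chapter 9]{Bes87} give
\begin{gather*}
\Ric(e_i,e_j)=\Big(-\eps^2\frac{f''}f-\frac12\Omega^2|J|^2\Big)\delta_{ij},\\
\Ric(U,U)\ge\Ric_k(U,U),\qquad |\Ric(e_i,U)|\le|\partial_r\Omega|\,|J|\le C_T\eps^2 .
\end{gather*}
For large $T$, \eqref{fa} shows that the horizontal term is at least $c_T\eps^2$ on $[4,T]$. The square of the mixed term is $O(\eps^4)$. So $\Ric\ge0$ for small $\eps$.
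\end{proof}

\subsection{Proof of Theorem \ref{Example}}
Put $\phi(\rho):=\max\{1,\inf_{r\ge\rho/2}\varphi(r)\}$. Then $\phi$ is nondecreasing and unbounded, and $\phi(2r)\le\varphi(r)$ for large $r$. Put $\delta_i:=4^{-i}$.

\medskip
\textbf{The induction.} We construct capped cylinders $(W^i,g_i)$ over cross-sections $\Sigma_i$ whose types run cyclically through (I), (II), (III). Let $W^0=\R^2\times S^m$, where $\R^2$ carries a rotationally symmetric metric of nonnegative curvature with a cylindrical end and $S^m$ is round. Fix $p$ in the interior of its core.

Suppose that $W^i$ has been constructed. Let $C_i$ be the constant of Lemma~\ref{Cycle} for $\Sigma_i$, enlarged so that $C_i\ge2\vol(\Sigma_i)$. For a large $D$, put
\[
N_i:=W^i_D,\qquad d_i:=d_{g_i}(p,\partial N_i).
\]
As $D\to\infty$, we have $d_i\to\infty$ and $\vol_{g_i}(N_i)/d_i\to\vol(\Sigma_i)$. We can therefore arrange that
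\begin{equation}\label{Wait}
\vol_{g_i}(N_i)\le C_id_i,\qquad C_i\le\delta_i\min\{d_i,\phi(d_i)\}.
\end{equation}
For $i\ge1$, we also arrange that $d_i\ge2d_{i-1}$ and that $N_{i-1}$ lies in the interior of $N_i$.

Choose a neighborhood $\mathcal U_i$ of $g_i|_{N_i}$. For small $\eps$, Lemma~\ref{Cycle} gives an extension $E_i$ of $\Sigma_i$ of slope $\eps$ that satisfies \eqref{Slow} with constants $C_i$ and $\delta_i$. Lemma~\ref{Tilt} gives a metric in $\mathcal U_i$ to which $E_i$ attaches smoothly. This defines the capped cylinder
\[
W^{i+1}:=N_i\cup E_i .
\]
Its metric $g_{i+1}$ has $\Ric>0$ in the interior of $N_i$.

Let $M:=\bigcup_iN_i$. We take the neighborhoods $\mathcal U_i$ so small that the $g_i$ converge smoothly on compact sets to a metric $g$ with
\begin{equation}\label{Bilip}
\tfrac14g_i\le g\le4g_i\quad\text{on }N_i\text{ for every }i,
\end{equation}
and with $\Ric_g>0$. To see that the last requirement can be met, note that $g_{j+2}$ satisfies $\Ric>c_j$ on the compact set $N_j$ for some $c_j>0$. Each later stage has to preserve only finitely many of these strict inequalities. Since $d_g(p,\partial N_i)\ge d_i/2\to\infty$, the metric $g$ is complete.

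\medskip
\textbf{The fundamental group.} The manifold $N_0$ is simply connected. Suppose that $\pi_1(N_i)$ is cyclic of order $q$ and is generated by the image of $\pi_1(\Sigma_i)$. Let $e\in\{1,2\}$ be the degree of $E_i$. By van Kampen's theorem,
\[
\pi_1(N_{i+1})=\langle x,z\mid x^q=1,\ x=z^e\rangle\cong\Z/eq\Z,
\]
where $z$ is represented by a generator of $\pi_1(\Sigma_{i+1})$. In particular, $\pi_1(N_i)$ injects into $\pi_1(N_{i+1})$. Every third extension has degree $2$, so
\[
\pi_1(M)=\varinjlim\pi_1(N_i)\cong\Z[\tfrac12]/\Z,\qquad |\pi_1(N_i)|\le2^i .
\]

\medskip
\textbf{The volume growth.} Let $d_i/2\le r\le d_{i+1}/2$. By \eqref{Bilip}, $B_r(p)\subset N_{i+1}$. Moreover, every point of $B_r(p)\setminus N_i$ lies within distance $2r$ of $\partial E_i$ in the metric of $E_i$. By \eqref{Slow} and \eqref{Wait},
\begin{align*}
\vol(B_r(p))&\le2^n\big(C_id_i+v_{E_i}(2r)\big)\\
&\le2^n\big(4C_ir+4\delta_ir^2\phi(2r)\big)\le2^{n+4}\delta_i\,r^2\phi(2r).
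\end{align*}
For $r=d_i/2$, the ball lies in $N_i$, so
\[
\vol(B_r(p))\le2^nC_id_i\le2^{n+1}\delta_i\,r\phi(2r).
\]
In the same range of $r$, the ball $B_r(\tilde p)\subset\tilde M$ lies in one component of the preimage of $N_{i+1}$. This component covers $N_{i+1}$ with at most $2^{i+1}$ sheets, so $\vol(B_r(\tilde p))\le2^{i+1}\vol(B_r(p))$. Since $2^{i+1}\delta_i\to0$, both $M$ and $\tilde M$ satisfy \eqref{Growth}. \qed

\section{Finite Generation and Quadratic Volume Growth}

\subsection{A volume estimate for two distance functions}
The sum and the difference of two distance functions have orthogonal gradients. This allows us to localize the Laplacian comparison in both variables at once.

\begin{lem}\label{TwoDist}
Let $u,b$ be Lipschitz functions on a complete manifold, with $|\nabla u|=|\nabla b|=1$ almost everywhere. Put $s=u+b$, $t=u-b$ and $U=\{|t|<4\delta\}$, where $\delta>0$. Suppose that:
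\begin{itemize}
\item on $U$ we have $s\ge-3$, and $\Delta u,\Delta b\le c_0$ in the sense of distributions, where $c_0>0$;
\item the set $U\cap\{s\le2\}$ is bounded and has volume at most $V$.
\end{itemize}
Then, for $0<\eta\le\delta$ and $0<\mu\le1$,
\[
\int_{\{|t|\le\eta,\ |s|<\mu\}}|\nabla s|^2\le C(\delta,c_0)\,\eta\mu V.
\]
\end{lem}

\begin{proof}
On $U$, the distributions $c_0-\Delta u$ and $c_0-\Delta b$ are nonnegative Radon measures. We may therefore integrate by parts against compactly supported Lipschitz functions.

Choose a cutoff $\zeta=\zeta(s,t)$ with values in $[0,1]$ and $|\nabla\zeta|\le C$. We require that it equal $1$ on $\{|t|\le2\delta,\ s\le1\}$ and be supported in $\{|t|\le3\delta,\ s\le2\}$. Then
\[
\int\zeta\,d(c_0-\Delta u)=\int\big(c_0\zeta+\langle\nabla\zeta,\nabla u\rangle\big)\le CV.
\]
The same holds for $b$, so $\int\zeta\,d|\Delta t|\le CV$. Let $\bar t$ be the truncation of $t$ to $[-2\eta,2\eta]$. Testing $\Delta t$ against $\zeta\bar t$ gives
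\begin{equation}\label{Slab}
\int_{\{|t|<2\eta,\ s\le1\}}|\nabla t|^2
\le-\int\bar t\,\langle\nabla\zeta,\nabla t\rangle-\int\zeta\bar t\,d\Delta t\le C\eta V.
\end{equation}

Next, let $\theta=\theta(t)$ be a Lipschitz cutoff that equals $1$ for $|t|\le\eta$ and $0$ for $|t|\ge2\eta$. Put $c=c_0/2$ and $H(s)=e^{-cs}\ell(s)$. Here $\ell$ equals $1$ for $s\le-\mu$, equals $0$ for $s\ge\mu$, and is linear in between. Almost everywhere,
\[
\langle\nabla s,\nabla t\rangle=0,\qquad |\nabla s|^2+|\nabla t|^2=4.
\]
Testing $\Delta s\le2c_0$ against $\theta H$ therefore gives
\[
-\int\theta H'|\nabla s|^2\le c\int\theta H\big(|\nabla s|^2+|\nabla t|^2\big).
\]
Now $-H'-cH=(2\mu)^{-1}e^{-cs}\mathbf 1_{\{|s|<\mu\}}$, and $H\le e^{3c}$ on $U$. Thus
\[
\frac{e^{-c}}{2\mu}\int_{\{|t|\le\eta,\ |s|<\mu\}}|\nabla s|^2
\le ce^{3c}\int_{\{|t|<2\eta,\ s\le1\}}|\nabla t|^2,
\]
and \eqref{Slab} finishes the proof.
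\end{proof}

\subsection{Proof of Theorem \ref{Quadratic} and Corollary \ref{Threshold}}
After taking a product with a circle, we may assume $n\ge3$. Suppose that $\pi_1(M)$ is not finitely generated, and take $q_j$ and $R_j$ from Theorem~\ref{Cut}. Along a subsequence, the functions
\[
u_j:=d(\cdot,q_j)-R_j
\]
converge locally uniformly to a $1$-Lipschitz function $b$ with $b(p)=0$. From every point there issues a ray along which $b$ decreases at unit rate, so $|\nabla b|=1$ almost everywhere. By Laplacian comparison, $\Delta b\le0$.

Put $s_j=u_j+b$ and $t_j=u_j-b$. Applying Theorem~\ref{Cut} with $x=q_i$ and letting $i\to\infty$, we obtain $b(q_j)\ge-R_j+SR_j$. Equivalently, $t_j(q_j)\le-SR_j$. Since $t_j$ is $2$-Lipschitz, the set $U_j:=\{|t_j|<SR_j/2\}$ has distance at least $SR_j/4$ from $q_j$. Hence, on $U_j$,
\[
\Delta u_j\le\frac{4(n-1)}{SR_j},\qquad s_j=2u_j-t_j\ge-3R_j .
\]
Since $u_j=(s_j+t_j)/2$, we also have $U_j\cap\{s_j\le2R_j\}\subset B_{4R_j}(p)$.

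After distances are divided by $R_j$, Lemma~\ref{TwoDist} applies with $\delta=S/8$ and $c_0=4(n-1)/S$. On $B_1(p)$ we have $|s_j|<2$ and $|t_j|\le\eta_j$, for some positive $\eta_j\to0$. Take $\eta=\eta_j/R_j$ and $\mu=2/R_j$. Returning to the original scale, we get, for large $j$,
\[
\int_{B_1(p)}|\nabla u_j+\nabla b|^2\le C(n)\,\eta_j\,\frac{\vol(B_{4R_j}(p))}{R_j^2}.
\]
The integrand equals $2+2\langle\nabla u_j,\nabla b\rangle$, and $\nabla u_j\to\nabla b$ weakly in $L^2(B_1(p))$. So the left side tends to $4\vol(B_1(p))>0$. It follows that $\vol(B_{4R_j}(p))/R_j^2\to\infty$, contrary to the hypothesis. This proves Theorem~\ref{Quadratic}.

Corollary~\ref{Threshold} follows from Theorem~\ref{Quadratic} when $\varphi$ is bounded, and from Theorem~\ref{Example} when it is unbounded. \qed

\section*{Appendix: Proof of Lemma \ref{Tilt}}

Let $g$ be the metric of $W$. Choose a ball $B$ in the interior of the core such that $\Ric_g>0$ on $\bar B$. Choose a Morse function $u$ on $W$ that equals $r-D$ on the cylinder and is negative on the core. It has finitely many critical points. After composing $u$ with a diffeomorphism supported in the interior of the core, we may assume that they all lie in $B$.

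Let $\zeta(r)$ be a smooth function that equals $0$ for $r\le D-1$ and $r-D$ for $r\ge D-\frac12$. Define $g_\eps$ on $W_{D+1}$ by replacing the metric of the cylinder with
\[
dr^2+(1+\eps\zeta)^2k+d\xi^2\qquad\text{or}\qquad dr^2+k+(1+\eps\zeta)^2d\xi^2 .
\]
Then $g_\eps\to g$ smoothly as $\eps\to0$. For small $\eps$, the metric $g_\eps$ has $\Ric\ge0$ where $r\ge D-\frac12$. Indeed, in the first case it is locally the product of a line and the cone over $\eps^2k$. In the second case it is locally the product of $k$ and a flat surface.

Put $F(u)=e^{\lambda/u}$ for $u<0$ and $F(u)=0$ for $u\ge0$. For $u<0$,
\[
\frac{F''}{|F'|}=\frac{\lambda-2|u|}{u^2}.
\]
This tends to infinity as $\lambda\to\infty$, uniformly on the interior of $W_D$. For $0\le\eps\ll1$ and $0<\tau\le1/\sup|F'|$, the conformal change formula gives
\begin{align*}
\Ric(e^{-2\tau F}g_\eps)-\Ric(g_\eps)
&=(n-2)\big(\tau\Hess F+\tau^2dF\otimes dF\big)\\
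&\qquad+\big(\tau\Delta F-(n-2)\tau^2|\nabla F|^2\big)g_\eps\\
&\ge\tau\big(F''|\nabla u|^2-C|F'|\big)g_\eps ,
\end{align*}
where $C$ is independent of $\lambda$, $\tau$ and $\eps$. Since $|\nabla u|$ is bounded below outside $B$, we can fix $\lambda$ so that the last expression is positive on $\{u<0\}\setminus B$.

Next fix $\tau$ so small that $e^{-2\tau F}g$ lies in the interior of $\mathcal U$ and has $\Ric>0$ on $\bar B$. It then has $\Ric>0$ on all of $\{u<0\}$. For small $\eps$, continuity shows that $e^{-2\tau F}g_\eps$ lies in $\mathcal U$ and has $\Ric>0$ on the compact set $W_{D-1/2}$. On $D-\frac12\le r<D$, it has $\Ric>0$ by the displayed inequality. On $D\le r<D+1$, it is the required collar. \qed

\end{document}
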